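# Theta functions and pushforwards from compactified Jacobians in every weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a closed formula, a sum over spanning trees, for the pushforward to $\overline{\mathcal M}_{g,n}$ of every monomial in the tautological divisor classes on a fine compactified Jacobian. It holds in all weights and for all nondegenerate stability conditions. Bae, Molcho and Pixton computed these pushforwards in weight at most $2g$. The same method proves, over $\mathbb C$, the conjecture of Bae, Feusi, Iribar López and Molcho that pushforward preserves small tautological rings on toroidal compactifications of the universal abelian variety.

## 1. Introduction

We work over $\mathbb C$, with rational Chow groups, and assume $g\ge1$. Tensor products of line bundles on curves are written additively.

### 1.1. Known results

Let $\pi:\overline J^\epsilon\to\overline{\mathcal M}_{g,n}$ be the compactified Jacobian of a nondegenerate stability condition $\epsilon$ of degree $d$ [KP]. Let $L$ be the universal line bundle on the universal quasi-stable curve $p$. We write $\langle N,N'\rangle$ both for the Deligne pairing and for its class $p_*(c_1(N)c_1(N'))$. For $n\ge1$, trivialize $L$ along the marking $x_1$ and put
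$$\Theta=-\tfrac12\langle L,L\rangle,\qquad \kappa_{0,1}=\langle L,\omega_{\log}\rangle,\qquad \xi_i=\langle L,x_i\rangle .$$
The *weight* of $\Theta^{k_0}\kappa_{0,1}^{k_1}\xi_2^{k_2}\cdots\xi_n^{k_n}$ is $2k_0+k_1+\dots+k_n$. Bae, Molcho and Pixton [BMP, Theorem 1.1] prove that the pushforward of such a monomial

* (a) vanishes in weight less than $2g$;
* (b) is, up to an explicit constant, a top-degree coefficient of the double ramification formula in weight $2g$;
* (c) is tautological in every weight.

In weight greater than $2g$ the pushforward depends on $\epsilon$, and their induction gives no closed formula. The cohomology ring of $\overline J^\epsilon$ itself depends on $\epsilon$ [BMSY].

For the universal abelian variety, Bae, Feusi, Iribar López and Molcho [BFIM] prove that pushforward preserves tautological classes over the locus of torus rank at most one. Their Conjecture 1 is the corresponding statement in arbitrary torus rank. Its analogue for compactified Jacobians has been announced by Bae and Molcho [BMP, §1.9].

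### 1.2. New results

Let $M$ be any $\mathbb Q$-line bundle of degree $d$ on the universal stable curve, and put
$$\Theta_M=-\tfrac12\langle L-M,L-M\rangle\in \mathrm{CH}^1(\overline J^\epsilon).$$
This class does not depend on the normalization of $L$, so it is also defined for $n=0$.

Let $\Gamma$ be a stable graph. For a set $V$ of vertices, let $M(V)$ be the degree of $M$ on the corresponding subcurve, and let $\operatorname{val}(V)$ be the number of edges joining $V$ to its complement. Call $V$ *biconnected* if $V$ and its complement are nonempty and connected. Nondegeneracy of $\epsilon$ means that $\epsilon(V)\notin\mathbb Z+\frac12\operatorname{val}(V)$ for all biconnected $V$. So there is a unique number
$$\bar\epsilon(V)\in\mathbb Z+\tfrac12(\operatorname{val}(V)-1)\quad\text{with}\quad|\bar\epsilon(V)-\epsilon(V)|<\tfrac12 .$$

Orient the edges of $\Gamma$ and give each a variable $z_e$. Let $T$ be a spanning tree.

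* For $e\in T$, let $V_{e,T}$ be the vertex set of the component of $T-e$ containing the head of $e$.
* For $e\notin T$, let $z_{e,T}$ be the signed sum of the variables around the cycle in $T+e$, with $z_e$ counted positively.

Define
$$K_\Gamma(M,t;z)=\sum_T\ \prod_{e\in T}e^{(\bar\epsilon(V_{e,T})-M(V_{e,T}))z_e}\prod_{e\notin T}\frac{2t\sinh(z_e/2)}{e^{tz_{e,T}}-1}.$$
At $t=0$ the last factor is $2\sinh(z_e/2)/z_{e,T}$. We shall see that $K_\Gamma$ is a power series in $z$. We shall also see that
$$\mathsf Z^\epsilon(M,t)\big|_\Gamma=\exp\Big(\frac12\sum_e\ell_e\frac{\partial^2}{\partial z_e^2}\Big)K_\Gamma(M,t;z)\Big|_{z=0}$$
is independent of the orientation and defines a piecewise power series in the edge lengths $\ell_e$. Its degree $c$ part $\mathsf Z^\epsilon_c$ is polynomial in $(M,t)$.

A piecewise power series gives a tautological class by the usual rule [HMPPS]. For each $\Gamma$, keep the terms divisible by $\prod_e\ell_e$ and divide by this product. Substitute $\ell_e=-\psi_h-\psi_{h'}$ for $e=(h,h')$, apply $j_{\Gamma*}/|\operatorname{Aut}\Gamma|$, and sum over $\Gamma$.

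**Theorem A.** *For every nondegenerate $\epsilon$ and every $M$ of degree $d$,*
$$\pi_*\exp(\Theta_M)=\mathsf Z^\epsilon(M,0).\tag{1}$$
*More precisely, with $r$ a formal variable and $T_\pi$ the virtual relative tangent bundle,*
$$\pi_*\big(e^{r\Theta_M}\operatorname{td}(T_\pi)\big)=e^{-\lambda_1/2}\sum_{c\ge0}r^{g+c}\,\mathsf Z^\epsilon_c(M,1/r).\tag{2}$$

**Corollary B.** *Let $n\ge1$ and $M=\sum_{i=1}^na_ix_i-b\,\omega_{\log}$, where $a_1=d+(2g-2+n)b-\sum_{i\ge2}a_i$. For all $k_0,\dots,k_n\ge0$, the class*
$$\pi_*\Big(\frac{\Theta^{k_0}}{k_0!}\,\frac{(-\kappa_{0,1})^{k_1}}{k_1!}\prod_{i=2}^n\frac{\xi_i^{k_i}}{k_i!}\Big)$$
*is the coefficient of $b^{k_1}a_2^{k_2}\cdots a_n^{k_n}$ in the part of codimension $c=k_0+\dots+k_n-g$ of*
$$\exp\Big(\frac{b^2}2\kappa_1-\sum_{i=1}^n\frac{a_i^2}2\psi_i\Big)\,\mathsf Z^\epsilon(M,0).$$

This removes the restriction on the weight. It contains (a), (b) and (c), as we check in §5, and its proof does not use them.

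Formula (2) also interprets the whole of Pixton's polynomial $\mathsf{DR}^{c,r}_g(b;\mathsf a)$ in $r$ [JPPZ], whose constant term is the double ramification formula.

**Corollary C.** *Let $n\ge1$, let $N=\sum a_ix_i-b\,\omega_{\log}$ have integer coefficients and degree $0$, and let $\delta$ be the total boundary class. For a suitable $\epsilon$ of degree $g-1$,*
$$\sum_c(-1)^cr^{g-c}\,\mathsf{DR}_g^{c,r}(b;\mathsf a)=e^{\lambda_1/2}\,\pi_*\Big(e^{\,r(\Theta_{\omega/2}-\delta/8)+\langle L-\omega/2,N\rangle}\operatorname{td}(T_\pi)\Big).$$
*In particular, $\mathsf{DR}^{c,r}_g(b;\mathsf a)$ is divisible by $r^{c-g}$ for $c>g$.*

Divisibility by the first power of $r$ is the vanishing theorem of Clader and Janda [CJ].

Write $\mathsf{PP}(B)\subset\mathrm{CH}^*(B)$ for the ring of classes of strict piecewise polynomials.

**Theorem D.** *Let $\pi:\overline{\mathcal X}_g\to\overline{\mathcal A}_g$ be a toroidal, possibly partial, compactification of the universal principally polarized abelian variety, with both stacks smooth and $\pi$ proper. Let $\theta$ be any extension of the symmetric theta class trivialized along the zero section. Then*
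$$\pi_*(\theta^kf)\in\mathsf{PP}(\overline{\mathcal A}_g)\qquad\text{for all }k\ge0,\ f\in\mathsf{PP}(\overline{\mathcal X}_g).$$
*Likewise $\pi_*(\Theta_M^kf)\in\mathsf{PP}(\overline{\mathcal M}_{g,n})$ for all $M$, $k$ and $f\in\mathsf{PP}(\overline J^\epsilon)$.*

The first statement is [BFIM, Conjecture 1] over $\mathbb C$. We do not treat positive characteristic.

### 1.3. Method

We compute the Chern character of the bundle of theta functions of level $r$ and apply Riemann–Roch. Several ideas come from earlier work.

* Chern characters of Verlinde bundles were computed from their projectively flat connections in [MOPPZ].
* Lemma 1 is modelled on the description of Chern classes of toric vector bundles by Klyachko and Payne [Pay].
* In codimension one, the integral in Proposition 3 is a version of the tropical moment of [dJS].
* The polytopes in §5 go back to Oda and Seshadri [OS].
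* The shape of $K_\Gamma$ generalizes Zagier's formula for the double ramification coefficients, recalled in [BMP].

## 2. A lemma on Chern characters

Let $B$ be a smooth, connected, separated Deligne–Mumford stack of finite type, with a normal crossings divisor $\partial B$ and complement $U$. A *chart* is a small polydisc $S$, étale over $B$, in which $\partial B=\{q_1\cdots q_k=0\}$.

A piecewise polynomial assigns to each chart a polynomial in $\ell_1,\dots,\ell_k$. These must be compatible: on passing to a nearby chart, the variables of the branches that disappear are set to zero. There is a ring homomorphism from piecewise polynomials to $\mathrm{CH}^*(B)$. It sends a piecewise linear function to the corresponding boundary divisor and commutes with pullback [MPS]. Pushforward along a toroidal modification of smooth stacks preserves $\mathsf{PP}$ [PRSS, Proposition 67].

**Lemma 1.** *Let $\mathcal E$ be a vector bundle and $H$ a line bundle on $B$. Suppose that $\mathcal E\otimes H^{1/2}$ (with the square root taken locally) has a flat connection over $U$ such that:*

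1. *The horizontal sections become single-valued and algebraic on a finite cover of $U$.*
2. *On each chart there are a multivalued horizontal basis $\sigma_\alpha$ and vectors $a_\alpha\in\mathbb Q^k$ such that, after extracting roots of the $q_i$, the sections $q^{-a_\alpha}\sigma_\alpha$ form a holomorphic frame.*

*Then the series $\sum_\alpha\exp(a_\alpha\cdot\ell)$ define a piecewise power series, and its class is $\operatorname{ch}(\mathcal E)\,e^{c_1(H)/2}$.*

*Proof.* The vectors $-a_\alpha$ are the joint eigenvalues of the residues of the connection. So they are intrinsic, and the series are compatible.

Choose a proper, surjective, generically finite map $Y\to B$ from a smooth variety with the following properties: the preimage $\partial Y$ of $\partial B$ has simple normal crossings, $H$ has a square root on $Y$, and the horizontal sections are algebraic on $Y\setminus\partial Y$. Pullback to $Y$ is injective on rational Chow groups, and it preserves the hypotheses. So we may assume $B=Y$. Now the $a_\alpha$ are integral, and the $\sigma_\alpha$ on every chart form a basis of one vector space $F$ of global sections over $U$.

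Subdivide the cone complex along the hyperplanes $a_\alpha\cdot\ell=a_\beta\cdot\ell$ and take a smooth refinement. After the corresponding modification, on each chart we can number the basis so that $a_1\le a_2\le\cdots$ coordinatewise. Condition 2 is then preserved if we add to $\sigma_j$ a constant combination of the later $\sigma$'s.

Fix a complete flag in $F$. Any two complete flags have a common adapted basis. So on each chart we may assume that every subspace of the fixed flag is spanned by some of the $\sigma_j$. The flag therefore extends to a flag of subbundles of $\mathcal E\otimes H^{1/2}$. Its graded pieces are $\mathcal O(\Delta_j)$ for boundary divisors $\Delta_j$, which on each chart are a permutation of the divisors of the $q^{a_j}$. Hence the Chern character is $\sum_je^{\Delta_j}$, the class of the stated series. ∎

## 3. Theta functions on a degenerating family

Let $G\to B$ be a semi-abelian scheme whose restriction $A\to U$ is a principally polarized abelian scheme of dimension $g$. Let $\mathbb E$ be its Hodge bundle, and $\lambda_1=c_1(\mathbb E)$. Let $\mathcal T$ be the canonical symmetric rigidified line bundle on $A$ inducing twice the polarization, so that $\theta=\frac12c_1(\mathcal T)$. Put $\mathbf e(x)=e^{2\pi ix}$. We use two classical facts.

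**(T1)** A local symplectic basis of homology gives $A=\mathbb C^g/(\mathbb Z^g+\tau\mathbb Z^g)$, with coordinate $\zeta$. The pullback of $\mathcal T$ to $\mathbb C^g$ has a unique frame $s$ with $s(0)=1$ and
$$s(\zeta+v'+\tau v)=\mathbf e(v\cdot\tau v+2v\cdot\zeta)\,s(\zeta)\qquad(v,v'\in\mathbb Z^g).\tag{3}$$
Under $[m]^*\mathcal T=\mathcal T^{m^2}$ we have $s(m\zeta)=s(\zeta)^{m^2}$. For even $r>0$, the sections
$$\vartheta_\alpha=\sum_{v\in\alpha+\mathbb Z^g}\mathbf e\big(r(\tfrac12v\cdot\tau v+v\cdot\zeta)\big)\,s(\zeta)^{r/2},\qquad\alpha\in\tfrac1r\mathbb Z^g/\mathbb Z^g,$$
form a basis of the sections of $\mathcal T^{r/2}$ on each fibre. By the theta transformation formula, the $\mathbb C$-span of the
$$\sigma_\alpha=\vartheta_\alpha\otimes(d\zeta_1\wedge\dots\wedge d\zeta_g)^{1/2}$$
does not depend on the symplectic basis. The $\sigma_\alpha$ are single-valued and algebraic on a finite level cover. (A theta structure determines the basis algebraically up to a common factor. That factor is fixed by the theta constants, which are modular forms of weight $\frac12$.) See [Ig, Chapters II and V] and [Mum].

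**(T2)** On a chart $S$, choose the symplectic basis so that the span of the $A$-cycles contains the vanishing cycles. Then $d\zeta_1,\dots,d\zeta_g$ is a frame of $\mathbb E$ on $S$. The coordinate $\mathbf e(\zeta)$ gives a surjective local isomorphism $(\mathbb C^*)^g\times S\to G|_S$, and
$$\tau=\sum_iQ_i\frac{\log q_i}{2\pi i}+(\text{holomorphic on }S),$$
with $Q_i$ integral, symmetric and positive semidefinite. See [FC, Chapters III–IV]. We write $Q_i(v)=v\cdot Q_iv$.

**Lemma 2.** *Extend $\mathcal T$ to a rigidified line bundle on $G$. Then $s$ extends to a frame of its pullback to $(\mathbb C^*)^g\times S$.*

*Proof.* For $r=2$, the function $\vartheta_0/s$ is holomorphic on $(\mathbb C^*)^g\times S$, because its Fourier coefficients are holomorphic on $S$. Since $\sigma_0$ is algebraic on a finite cover, $s$ is meromorphic along the boundary. It has no zeros or poles elsewhere, so it is a monomial $q^a$ times a frame. Finally, $s(0)=1$ gives $a=0$. ∎

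Call $\pi:X\to B$ a *Néron family* if it is flat and projective with reduced fibres, $X_U$ is an $A$-torsor, and the following holds.

**(N)** For each component $R$ of the geometric fibre over a generic point of $\partial B$, there is an étale local section $y$ through $R$ such that $a\mapsto y+a$ extends to an open immersion of a neighbourhood of the zero section of $G$ into $X$.

A *theta class* is a $\mathbb Q$-line bundle $D$ on $X$ with an identification $D|_{X_U}=\frac1{2m^2}h^*\mathcal T$. Here $m\ge1$, and $h:X_U\to A$ is a map satisfying $h(x+a)=h(x)+ma$.

Fix a chart, and take a branch of the finite étale cover $h^{-1}(0)\to U$ as origin of $X_U$. Then $\zeta$ is a coordinate on $X_U$, and $s(\zeta)$ is a frame of $2D$. For a section $y$ as in (N) over $\{q_i=0\}$, and a branch $\zeta(y)$ of its coordinate, put
$$\rho=\operatorname{ord}_{q_i}\mathbf e(\zeta(y))\in\mathbb Q^g,\qquad\varphi=\tfrac12\operatorname{ord}_{q_i}s(\zeta(y))\in\mathbb Q .$$
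The second order is taken in $y^*(2D)$.

These orders exist for the following reason. At the generic point of $\{q_i=0\}$, $G$ is the identity component of the Néron model [BLR, §7.4]. So some multiple of $h(y)$ is a section of $G$ there, and a multiple of $\zeta(y)$ equals $\tau v$ plus a holomorphic function. This shows that $\rho$ exists and lies in $Q_i\mathbb Q^g$. Together with (3) and Lemma 2, it also shows that $s(\zeta(y)+\zeta')$ is meromorphic along $q_i=0$, after extracting a root of $q_i$.

Let $\Xi_i$ be the set of pairs $(\rho,\varphi)$ obtained from one section $y$ for each $R$ and all branches of $\zeta(y)$. For $w\in\mathbb R^g$ define
$$\mu_i(w)=\min_{(\rho,\varphi)\in\Xi_i}\big(\tfrac12Q_i(w)+w\cdot\rho+\varphi\big).\tag{4}$$
By (3), changing the branch by $\tau v$ has the same effect on the bracket as replacing $w$ by $w+v$. So the minimum exists, and $\mu_i$ is continuous, $\mathbb Z^g$-periodic, and quadratic on the cells of a rational polyhedral decomposition.

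**Proposition 3.** *Let $D$ be a relatively ample theta class on a Néron family. For all sufficiently divisible $r>0$,*
$$\operatorname{ch}\big(\pi_*\mathcal O(rD)\big)=e^{-\lambda_1/2}\sum_{\alpha\in\frac1r\mathbb Z^g/\mathbb Z^g}\exp\Big(r\sum_i\mu_i(\alpha)\ell_i\Big).\tag{5}$$
*Moreover,*
$$\pi_*\big(e^D\cap[X]\big)=\int_{\mathbb R^g/\mathbb Z^g}\exp\Big(\sum_i\mu_i(w)\ell_i\Big)dw.\tag{6}$$
*The sum and the integral are piecewise power series on $B$.*

*Proof.* For sufficiently divisible $r$, the higher direct images vanish and $\mathcal E=\pi_*\mathcal O(rD)$ is a vector bundle. Over $h^{-1}(0)$ it is the bundle of theta functions in (T1). By (3), moving the origin by an $m$-torsion point permutes the $\vartheta_\alpha$ up to roots of unity. So the $\sigma_\alpha$ are horizontal for a flat connection on $\mathcal E\otimes(\det\mathbb E)^{1/2}$ over $U$, and condition 1 of Lemma 1 holds.

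We claim that the sections
$$\prod_iq_i^{-r\mu_i(\alpha)}\,\vartheta_\alpha\tag{7}$$
form a frame of $\mathcal E$. Extract roots of the $q_i$ so that they are single-valued, keeping the normalization $\operatorname{ord}q_i=1$. The total space is normal after this base change, since it is flat over a smooth base, with reduced fibres and smooth generic fibre. Because $\mathcal E$ is locally free, Hartogs' theorem reduces the claim to a general point of each divisor $\{q_i=0\}$.

Let $f_\alpha$ be meromorphic functions on the base near such a point. By normality, $\sum f_\alpha\vartheta_\alpha$ is regular if and only if it has nonnegative order along every component $R$. By (N), we may compute this order by substituting $\zeta=\zeta(y)+\zeta'$ and working on $(\mathbb C^*)^g\times S$, with coordinate $u=\mathbf e(\zeta')$.

The frame $s(\zeta(y)+\zeta')^{r/2}$ has no zeros or poles off the boundary. Its order can therefore be read at $\zeta'=0$, and it equals $r\varphi$. The remaining factor is a Laurent series in $u$. For $v\in\alpha+\mathbb Z^g$, the coefficient of $u^{rv}$ is
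$$f_\alpha\,\mathbf e\big(r(\tfrac12v\cdot\tau v+v\cdot\zeta(y))\big),\qquad\text{of order}\quad\operatorname{ord}f_\alpha+r\big(\tfrac12Q_i(v)+v\cdot\rho\big).$$
Distinct $v$ give distinct monomials, and the order of a Laurent series along $q_i=0$ is the least order of a coefficient. Hence $\sum f_\alpha\vartheta_\alpha$ is regular if and only if $\operatorname{ord}f_\alpha+r\mu_i(\alpha)\ge0$ for every $\alpha$. This proves the claim, and Lemma 1 gives (5).

Now apply Riemann–Roch [Ful, Theorem 18.3], after base change to a smooth quasi-projective cover of $B$. It shows that $\operatorname{ch}_c(\mathcal E)$ is a polynomial in $r$ of degree at most $g+c$, and that the coefficient of $r^{g+c}$ is $\pi_*(D^{g+c})/(g+c)!$. Divide the codimension $c$ part of (5) by $r^{g+c}$ and let $r\to\infty$; all the classes involved lie in one finite-dimensional space. The terms containing $\lambda_1$ tend to zero. The remaining term is a Riemann sum for the degree $c$ part of (6). ∎

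## 4. Compactified Jacobians

The *chamber* of $\epsilon$ is the set of $M$ of degree $d$ satisfying
$$|M(V)-\bar\epsilon(V)|<\tfrac12\quad\text{for all }\Gamma\text{ and all biconnected }V.\tag{8}$$
The multidegree of such an $M$ defines the same stable sheaves as $\epsilon$. The chamber is open. It is nonempty, because every stability condition is the multidegree of a $\mathbb Q$-line bundle on the universal curve [KP, §3].

The next lemma is known (see [Viv] for these polarizations). We include a proof to fix the normalization.

**Lemma 4.** *If $M$ lies in the chamber of $\epsilon$, then $\Theta_M$ is $\pi$-ample.*

*Proof.* It suffices to treat the fibre over one curve $C$. Twisting $L$ and $M$ by the same power of $\omega_{\log}$, we may assume that a multiple $H$ of $M-\omega/2$ is very ample on $C$. Stability is then slope stability with respect to $H$. So the fibre maps injectively to Simpson's moduli space of sheaves with Hilbert polynomial $P(k)=k\deg H+\chi$, where $\chi=d+1-g$ [Sim, §1].

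Let $\lambda_k'$ be the determinant of cohomology of $L+kH$. For $l\gg k\gg0$, the GIT polarization of Simpson's space is $P(k)\lambda'_l-P(l)\lambda'_k$. On the fibre, Riemann–Roch gives $\lambda'_k=\frac12\langle L,L-\omega\rangle+k\langle L,H\rangle$. Since $\frac{\chi}{\deg H}H=M-\omega/2$, the polarization equals
$$(l-k)\deg H\cdot\big(-\tfrac12\langle L,L\rangle+\langle L,M\rangle\big).$$
On the fibre this is a positive multiple of $\Theta_M$. ∎

Take for $G$ the Jacobian of line bundles of multidegree zero. The map $\pi$ is flat with reduced fibres. Over a general point of a boundary divisor the fibre is irreducible, and its line bundles form a single free $G$-orbit. So $\overline J^\epsilon$ is a Néron family.

The rigidified extension of $\mathcal T$ to $G$ is $K\mapsto\langle K,K\rangle^{-1}$. Thus $\Theta_M$ is a theta class, with $h(L)=mL-mM$ for any $m$ such that $mM$ is a line bundle.

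For $w\in\mathbb R^{E(\Gamma)}$, let $\partial w$ be the function on vertices given by inflow minus outflow. Let $r$ be even, with $rM$ of integral multidegree. Put
$$W_{\Gamma,r}(M)=\Big\{w\in\big(\tfrac1r\mathbb Z\cap[-\tfrac12,\tfrac12)\big)^{E(\Gamma)}:\ (\partial w)(v)+M(v)\in\mathbb Z\text{ for all vertices }v\Big\}.$$

**Proposition 5.** *For $M$ in the chamber of $\epsilon$ and $r$ sufficiently divisible, $e^{\lambda_1/2}\operatorname{ch}(\pi_*\mathcal O(r\Theta_M))$ is the class of the piecewise power series*
$$\Gamma\longmapsto r^{g-h^1(\Gamma)}\sum_{w\in W_{\Gamma,r}(M)}\exp\Big(\frac r2\sum_ew_e^2\ell_e\Big).$$

*Proof.* We compute the functions (4) on a chart $S$ centred at a curve with graph $\Gamma$. The boundary coordinates $q_e$ are the smoothing parameters of the nodes.

The $B$-cycles give a surjection $\gamma:\mathbb Z^g\to H_1(\Gamma,\mathbb Z)\subset\mathbb Z^{E(\Gamma)}$. Write $\gamma(v)_e=c_e\cdot v$ with $c_e\in\mathbb Z^g$. Up to sign, $c_e$ is the vector of periods of the normalized differentials on the vanishing cycle of $e$. Their integral across the neck $xy=q_e$, in the direction of $e$, is therefore $c_e\frac{\log q_e}{2\pi i}$ plus a holomorphic function [Fay, Chapter III]. In particular,
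$$Q_e(v)=(c_e\cdot v)^2.$$

Choose an $\epsilon$-stable line bundle $L_0$ over $S$. It gives a section $y$ that serves in (N) for every $e$. Represent $K=h(y)=mL_0-mM$ by a combination of sections through the smooth locus, and choose a 1-chain bounding this divisor on a smooth fibre. Let $m\nu_e$ be the signed number of times the chain crosses the neck $e$. Then $\partial\nu$ is the multidegree of $L_0-M$. Take $m\zeta(y)$ to be the integral of the normalized differentials over the chain; this fixes the origin. We obtain
$$\zeta(y)=\sum_e\nu_ec_e\frac{\log q_e}{2\pi i}+(\text{holomorphic}),$$
so $\rho=\nu_ec_e$ along $q_e=0$.

Next we show that $\varphi=\nu_e^2/2$. Equivalently, the section $s(m\zeta(y))$ of $\langle K,K\rangle^{-1}$ has order $m^2\nu_e^2$. We work near a general point of $\{q_e=0\}$.

*Suppose $e$ is nonseparating.* Then $K$ is a section of $G$, and $c_e\cdot\mathbb Z^g=\mathbb Z$. Choose $v$ with $c_e\cdot v=m\nu_e$. The function $m\zeta(y)-\tau v$ is holomorphic, so $s(m\zeta(y)-\tau v)$ has order zero by Lemma 2. By (3), $s(m\zeta(y))$ has order $Q_e(v)=m^2\nu_e^2$.

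*Suppose $e$ is separating.* Then $c_e=0$. Write $K=K'\pm m\nu_eC_1$, where $K'$ is a section of $G$ and $C_1$ is one component of the curve over $\{q_e=0\}$. By Lemma 2, $s(m\zeta(y))$ generates $\langle K',K'\rangle^{-1}$. Since $K'\cdot C_1=0$ and $C_1^2=-1$, its order in $\langle K,K\rangle^{-1}$ is $m^2\nu_e^2$. In this case, stability of $L_0$ and (8) also give $|\nu_e|<\frac12$.

Let $\|x\|$ be the distance from $x$ to $\mathbb Z$. In both cases (4) becomes
$$\mu_e(w)=\min_{v\in\mathbb Z^g}\tfrac12\big(\nu_e+c_e\cdot(w+v)\big)^2=\tfrac12\|\nu_e+\gamma(w)_e\|^2 .$$
The map $\alpha\mapsto\nu+\gamma(\alpha)$ modulo $\mathbb Z^{E(\Gamma)}$ sends $\frac1r\mathbb Z^g/\mathbb Z^g$ onto $W_{\Gamma,r}(M)$, with fibres of size $r^{g-h^1(\Gamma)}$. Now apply Lemma 4 and (5). ∎

## 5. Spanning trees and the proof of Theorem A

We use Brion's theorem [Br; BR]. It says that the sum of $e^{z\cdot w}$ over the lattice points of a rational polytope equals, as a meromorphic function of $z$, the sum of the corresponding series for its tangent cones at the vertices.

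**Lemma 6.** *Let $M$ lie in the chamber of $\epsilon$, and let $r$ be even with $rM$ of integral multidegree. Then*
$$r^{-h^1(\Gamma)}\sum_{w\in W_{\Gamma,r}(M)}e^{z\cdot w}=K_\Gamma(M,1/r;z).$$
*For $M$ in the closure of the chamber, the same holds for a suitable orientation of $\Gamma$.*

*Proof.* Choose $\eta\in\mathbb Q^{E(\Gamma)}$ with $0<\eta_e<1/r$ such that the multidegree $M'=M-\partial\eta$ satisfies (8) on $\Gamma$. Inside the chamber, any small positive $\eta$ will do. On its boundary, choose a small $\eta$ with nonzero entries that moves $M$ inwards, and orient the edges to make the entries positive.

Then $W_{\Gamma,r}(M)$ is the disjoint union, over integral multidegrees $\underline d$ of total degree $d$, of the sets of $\frac1r\mathbb Z$-points of the polytopes
$$P_{\underline d}=\big\{w:\ |w_e+\eta_e|\le\tfrac12\text{ for all }e,\quad\partial w=\underline d-M\big\}.$$

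Consider a vertex $w$ of $P_{\underline d}$. The edges with $|w_e+\eta_e|<\frac12$ form a forest. Extend it to a spanning tree $T$. Suppose some $e\in T$ were not in the forest. Then $w+\eta$ would be $\pm\frac12$ on every edge joining $V=V_{e,T}$ to its complement. This would give $M'(V)\in\mathbb Z+\frac12\operatorname{val}(V)$, contrary to (8). So the forest is $T$, and the vertex determines signs $\varsigma_e$, for $e\notin T$, by $w_e+\eta_e=\varsigma_e/2$.

Conversely, fix $T$ and such signs. For $e\in T$, summing the congruences over $V_{e,T}$ determines $w_e+\eta_e$ modulo $\mathbb Z$. By (8), the only admissible value is $\bar\epsilon(V_{e,T})-M'(V_{e,T})$. So each pair $(T,\varsigma)$ is a vertex of exactly one $P_{\underline d}$.

Define $w^0$ by $w^0_e=\varsigma_e/2$ for $e\notin T$, and $w_e^0=\bar\epsilon(V_{e,T})-M(V_{e,T})$ for $e\in T$. Let $\gamma_{e,T}$ be the cycle in $T+e$. The lattice points of the tangent cone at the vertex $(T,\varsigma)$ are
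$$w^0+\frac1r\sum_{e\notin T}j_e\gamma_{e,T},\qquad j_e\ge0\ \text{ if }\varsigma_e=-1,\qquad j_e\le-1\ \text{ if }\varsigma_e=1.$$
Sum the geometric series, and then sum over the signs. Each $e\in T$ contributes $e^{w_e^0z_e}$, and each $e\notin T$ contributes
$$\frac{e^{-z_e/2}}{1-e^{z_{e,T}/r}}+\frac{e^{z_e/2}}{e^{z_{e,T}/r}-1}=\frac{2\sinh(z_e/2)}{e^{z_{e,T}/r}-1}.$$
Brion's theorem gives the result. ∎

**Proof of Theorem A.** Consider the pairs $(M,1/r)$ with $M$ in the chamber and $r$ sufficiently divisible, depending on $M$. They are Zariski dense in the affine space of pairs $(M,t)$.

After clearing the linear denominators $z_{e,T}$, each component of $K_\Gamma$ that is homogeneous in $z$ is polynomial in $(M,t)$. On the dense set, Lemma 6 shows that $K_\Gamma$ has no poles, and that
$$\sum_cr^c\,\mathsf Z^\epsilon_c(M,1/r)\big|_\Gamma=r^{-h^1(\Gamma)}\sum_{w\in W_{\Gamma,r}(M)}\exp\Big(\frac r2\sum_ew_e^2\ell_e\Big).\tag{9}$$
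The right side is independent of the orientation and compatible with edge contractions. These two properties and the absence of poles are linear conditions on the coefficients. They therefore hold for all $(M,t)$, and $\mathsf Z^\epsilon(M,t)$ is well defined. By the second part of Lemma 6, (9) holds for all $M$ in the closed chamber and all even $r$ with $rM$ of integral multidegree.

On the dense set, (2) follows from Grothendieck–Riemann–Roch, Proposition 5 and (9). In each codimension, both sides of (2) are polynomials in $M$ and Laurent polynomials in $r$. Hence (2) holds identically. Taking the coefficient of $r^{g+c}$ in codimension $c$ gives (1). ∎

**Proof of Corollary B.** We have $\langle x_i,x_i\rangle=-\psi_i$, $\langle x_i,\omega_{\log}\rangle=0$, $\langle\omega_{\log},\omega_{\log}\rangle=\kappa_1$ and $\xi_1=0$. Hence
$$\Theta_M=\Theta-b\kappa_{0,1}+\sum_{i\ge2}a_i\xi_i+\sum_{i\geq 1}\frac{a_i^2}2\psi_i-\frac{b^2}2\kappa_1 .$$
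Substitute this in (1), apply the projection formula, and compare coefficients. ∎

**Proof of Corollary C.** For $n\ge1$, the walls $M(V)\in\mathbb Z+\frac12\operatorname{val}(V)$ form a locally finite arrangement of proper hyperplanes. So we can choose $\epsilon$ whose closed chamber contains $M=\omega/2+N/r$ for all large $r$.

Take $r$ large and even, and write $w_e=-\frac12+j_e/r$ with $0\le j_e<r$. The degree of $\omega$ at a vertex has the parity of the number of incident half-edges, legs excluded. So $w\in W_{\Gamma,r}(M)$ exactly when $\partial j\equiv-N\pmod r$ at every vertex. This says that $j$ is a weighting modulo $r$ in Pixton's sense.

In the language of piecewise polynomials, Pixton's formula reads
$$\sum_c\mathsf{DR}_g^{c,r}(b;\mathsf a)=e^{-\langle N,N\rangle/2}\,\mathsf P^r,\qquad\mathsf P^r|_\Gamma=r^{-h^1(\Gamma)}\sum_j\exp\Big(\sum_e\frac{j_e(r-j_e)}2\ell_e\Big).$$
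Since $\frac r2w_e^2=\frac r8-\frac{j_e(r-j_e)}{2r}$, equation (9) gives
$$\sum_cr^c\,\mathsf Z_c^\epsilon(M,1/r)=e^{r\delta/8}\sum_c(-r)^{-c}\,\mathsf P^r_c.\tag{10}$$
Also,
$$r\Theta_M=r\Theta_{\omega/2}+\langle L-\omega/2,N\rangle-\frac1{2r}\langle N,N\rangle.$$
Substituting both into (2) gives the identity for all large even $r$, hence identically. Its right side is polynomial in $r$ in each codimension, which gives the divisibility. ∎

**Comparison with [BMP].** Statement (c) is visible in Corollary B.

The definition of $K_\Gamma$ shows that $\mathsf Z_c^\epsilon$ has total degree at most $2c$ in $(M,t)$. Its part $\mathsf Z_c^{\rm top}$ of degree $2c$ does not involve $\bar\epsilon$. In Corollary B, the weight minus $2g$ equals $2c-(k_1+\dots+k_n)$. So the degree bound gives (a).

Solving (10) for $\mathsf P^r_c$ and setting $r=0$ gives $(-1)^c\mathsf Z_c^{\rm top}(N,1)$, which is Zagier's formula. The part of degree $2c$ in $N$ is $(-1)^c\mathsf Z_c^{\rm top}(N,0)$. In weight $2g$ we have $c=g-k_0$, so Corollary B gives $(-1)^{g-k_0}$ times the corresponding coefficient of $\mathsf{DR}_g^{g-k_0}(b;\mathsf a)$. This is (b).

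**An example of weight $2g+1$.** Take $(g,n,d)=(1,2,0)$ and the chamber containing $M=a(x_2-x_1)$ for $0<a<1$. Let $\Gamma$ have two vertices joined by two edges. Letting $r\to\infty$ in (9), the coefficient of $\ell_1\ell_2$ in $\mathsf Z^\epsilon(M,0)|_\Gamma$ is
$$\frac14\int_0^1\|w\|^2\,\|w+a\|^2\,dw=\frac1{576}-\frac1{24}\Big(a^4-2a^3+a^2-\frac1{30}\Big).$$
No other term of codimension two in Corollary B contains $a^3$, and $|\operatorname{Aut}\Gamma|=2$. So $\int_{\overline J^\epsilon}\xi_2^3=\frac14$. In the chamber $-1<a<0$ the value is $-\frac14$.

## 6. Toroidal abelian fibrations

Let $B$, $G$ and $A$ be as in §3.

**Theorem 7.** *Let $\pi:X\to B$ be projective and log smooth, with $X$ smooth and $\partial X=\pi^{-1}(\partial B)$ a normal crossings divisor. Assume that $X_U$ is an $A$-torsor, and that the identification $\omega_{X_U/U}=\pi^*\det\mathbb E$ extends to $\omega^{\log}_{X/B}=\pi^*\det\mathbb E$. If $D$ is a relatively ample theta class, then $\pi_*(D^kf)\in\mathsf{PP}(B)$ for all $k\ge0$ and $f\in\mathsf{PP}(X)$.*

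*Proof.* After iterated barycentric subdivision of $X$, the ring $\mathsf{PP}(X)$ is generated by the boundary divisors $\Delta_1,\dots,\Delta_p$ [MPS]. The subdivision is projective, so the pullback of $D$ becomes relatively ample after adding a boundary divisor. It therefore suffices to treat $f=\prod_j\Delta_j^{k_j}$.

We next apply toroidal weak semistable reduction [AK, §§4–5; Mol]. It gives a map $\beta:B'\to B$, a toroidal modification followed by a root construction along the boundary, with $B'$ smooth. The normalized main component $X'$ of $X\times_BB'$ is flat over $B'$ with reduced fibres. The class $D$ remains relatively ample, because $X'$ is finite over $X\times_BB'$. The hypothesis on $\omega^{\log}$ is preserved by subdivisions and by logarithmic base change.

We check (N) for $\pi':X'\to B'$. Work over the strict henselization at a generic point of $\partial B'$. The special fibre is reduced, so each component $R$ has a section $y$ through its smooth locus. By the Néron mapping property, $x\mapsto x-y$ extends from the smooth locus of $X'$ to the Néron model. It sends the smooth part of $R$ into the identity component $G$. By the hypothesis on $\omega^{\log}$, it pulls a generator of $\omega_{G/B'}$ back to a generator of $\omega_{X'/B'}$. So there it is étale and birational, hence an open immersion. Thus $X'$ is a Néron family.

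For all small rational $t_1,\dots,t_p$, the class $D+\sum t_j\Delta_j$ is a relatively ample theta class. By (6),
$$\pi'_*\exp\Big(D+\sum_jt_j\Delta_j\Big)\in\mathsf{PP}(B').$$
In each codimension this is a polynomial in the $t_j$, so its coefficients also lie in the subspace $\mathsf{PP}(B')$. Up to factorials, these coefficients are the classes $\pi'_*(D^k\prod_j\Delta_j^{k_j})$. Finally, $X'\to X$ is proper and birational, and $\beta_*$ maps $\mathsf{PP}(B')$ into $\mathsf{PP}(B)$. ∎

The proof is effective: the pushforwards are obtained from the Taylor coefficients of the integral (6).

**Proof of Theorem D.** Faltings and Chai [FC, Chapter VI, §1] construct a toroidal compactification $X_0\to B_0$ of the universal family with $\Omega^{1,\log}_{X_0/B_0}=\pi^*\mathbb E$ and with a relatively ample extension of the theta class.

Choose a smooth toroidal modification $B\to\overline{\mathcal A}_g$ that also maps to $B_0$. Choose a smooth projective subdivision $X$ of the pullback of $X_0$ to $B$ that refines the cone decomposition of $\overline{\mathcal X}_g$. Then $X\to B$ satisfies the hypotheses of Theorem 7, for some relatively ample theta class $D$. The pullback of $\theta$ differs from $D$ by a boundary divisor. Apply Theorem 7 and push forward along $B\to\overline{\mathcal A}_g$.

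The stack $\overline J^\epsilon$ is smooth, and it is log smooth over $\overline{\mathcal M}_{g,n}$ [BMP, §3]. The hypothesis on $\omega^{\log}$ holds on the locus of line bundles. The complement of that locus has codimension two, so the hypothesis holds everywhere. By Lemma 4, Theorem 7 applies to $\Theta_M$ for $M$ in the chamber. Since $\pi_*(\Theta_M^kf)$ is polynomial in $M$, the conclusion holds for all $M$. ∎
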